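\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Nrd}{\mathrm{Nrd}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\title{On K\"ahler groups with linear Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how rigid a K\"ahler group with linear Dehn function, that is, a hyperbolic K\"ahler group, can be. We construct a smooth complex projective surface whose fundamental group is non-elementary hyperbolic, has no cohomology in degrees one and two with coefficients in any unitary representation, and has Betti numbers $b_1=b_2=b_3=b_4=0$. As a consequence there is an infinite hyperbolic K\"ahler group with Kazhdan's property (T), and the Carlson--Toledo conjecture fails for hyperbolic groups.
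\end{abstract}

\maketitle

\section{Introduction}

The fundamental groups of compact K\"ahler manifolds are called \textit{K\"ahler groups}. The problem of describing them goes back to Serre; we refer to \cite{ABCKT} for background. Llosa Isenrich and Tessera \cite{LT} proposed to approach it through Dehn functions. The first case of their problem, that of a linear Dehn function, asks which hyperbolic groups are K\"ahler. The classical infinite examples are
\begin{itemize}
\item surface groups and, more generally, cocompact lattices in $PU(n,1)$; and
\item the fundamental groups of the negatively curved manifolds of Mostow and Siu \cite{MS}, Deraux \cite{Der}, and Stover and Toledo \cite{ST}.
\end{itemize}

These groups have two features in common. They act on a complex hyperbolic space with unbounded orbits, so they do not have property (T). They also carry a K\"ahler class in degree two. The second feature is predicted by a conjecture of Carlson and Toledo, according to which every infinite K\"ahler group has a finite index subgroup with positive second Betti number (see \cite{Kol95,KKM}). Reznikov \cite{Rez} linked the two by proving this conjecture for groups without property (T). Further non-vanishing results, in degrees two and four, concern K\"ahler groups with an unbounded linear representation \cite{KKM,Kli}. The recent examples of Hu and Wu \cite{HW} have no non-trivial linear representations, but they too have positive second Betti number.

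Since property (T) is common among hyperbolic groups, one is led to the following question.

\begin{question}\label{qnMain}
Can an infinite K\"ahler group with linear Dehn function have property (T)? If so, does it at least have some rational cohomology in low positive degree?
\end{question}

We answer both parts.

\begin{theorem}\label{thmMain}
There is a smooth complex projective surface whose fundamental group $G$ has the following properties:
\begin{enumerate}
\item $G$ is non-elementary hyperbolic; in particular it is infinite and has linear Dehn function;
\item $H^1(G;V)=H^2(G;V)=0$ for every unitary representation $V$ of $G$ on a Hilbert space;
\item $H^j(G;\QQ)=0$ for $1\leq j\leq 4$.
\end{enumerate}
\end{theorem}

Assertion (2) is the higher Kazhdan property $[T_2]$ of Bader and Sauer \cite{BS}. By (3), no rational cohomology class of positive degree on the surface comes from its fundamental group.

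\begin{corollary}\label{corRigid}
The hyperbolic K\"ahler group $G$ has property (T). All of its finite index subgroups have $b_1=b_2=0$, and every homomorphism $G\to GL(m,\CC)$ has finite image.
\end{corollary}

Gromov \cite{Gro91} observed that a compact K\"ahler manifold with hyperbolic fundamental group and trivial $\pi_2$ is \textit{K\"ahler hyperbolic}: on the universal cover its K\"ahler form has a bounded primitive. Every torsion-free group in the list above is the fundamental group of such a manifold. This is not true of hyperbolic K\"ahler groups in general, even virtually.

\begin{corollary}\label{corKH}
Let $M$ be a compact K\"ahler manifold whose fundamental group is a finite index subgroup of $G$. Then $H_2(M;\QQ)$ is spanned by spheres. In particular, $M$ is not K\"ahler hyperbolic.
\end{corollary}

The group $G$ is a quotient of a lattice in $PU(5,1)$. The lattice is chosen so that its cohomology outside the middle degree consists of the powers of the K\"ahler class $\omega$. Its ball quotient contains a totally geodesic surface, which is a quotient of a fake projective plane and whose orbifold fundamental group is virtually generated by torsion. We kill these torsion elements. On the side of complex geometry this amounts to resolving quotient singularities, so the result is a K\"ahler group. On the side of group theory it is a Dehn filling, provided that we first pass to a congruence subgroup in which the surface has a wide collar, so the result is hyperbolic. The filling destroys $\omega$ and $\omega^2$. Moreover, the class of the surface is proportional to $\omega^3$, however wide the collar is. By Hodge theory it therefore detects reduced cohomology in degrees one and two with arbitrary unitary coefficients.

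Several of the ingredients have a history. Bogomolov and Katzarkov \cite{BK} produced projective groups as quotients by means of orbifold singularities. Toledo \cite{Tol} used congruence subgroups to make totally geodesic subvarieties disjoint. The vanishing of cohomology for lattices coming from division algebras was studied by Clozel \cite{Clo}; we use the version given by $p$-adic uniformization. Our cup product argument is the one behind Venkataramana's Lefschetz theorem \cite{Ven}. One published input is computer-assisted: Theorem \ref{thmFPP} records data computed by Cartwright and Steger for one fake projective plane.

\medskip
\noindent\textbf{Structure.} Section \ref{secPrelim} collects the tools that we need. In Section \ref{secLattice} we construct the lattice. In Section \ref{secQuotient} we define $G$ and prove that it is hyperbolic and K\"ahler. Its Betti numbers are computed in Section \ref{secBetti}. In Section \ref{secUnitary} we treat unitary coefficients and deduce the results stated above. Section \ref{secQuestions} contains some open questions.

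\section{Rotating families and fundamental groups}\label{secPrelim}

A finitely presented group has linear Dehn function if and only if it is hyperbolic \cite{Gro87}, and we will work with the second condition. We write $\BB^n$ for complex hyperbolic $n$-space, viewed as the set of negative lines for a Hermitian form of signature $(n,1)$, and $\omega$ for its K\"ahler form. We abbreviate $\BB=\BB^5$.

\begin{lemma}\label{lemCollapse}
There is $\delta>0$ with the following property. Consider a family of closed convex subsets of $\BB$ at pairwise distance at least $2$, and let $Z$ be the length space obtained by collapsing each of them to a point. If $Z$ is geodesic, then it is $\delta$-hyperbolic.
\end{lemma}

\begin{proof}
We use the following criterion of Kapovich and Rafi \cite[Proposition 2.5]{KR}. Let $f$ be a Lipschitz map from a hyperbolic graph to a connected graph which is onto on vertices. Suppose that geodesics $[x,y]$ with $d(f(x),f(y))\leq 1$ have images of uniformly bounded diameter. Then the target is hyperbolic, with a constant depending only on the constants in the hypotheses.

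Replace $\BB$ and $Z$ by the uniformly quasi-isometric graphs obtained by joining points at distance at most $1$. Suppose that $x,y\in\BB$ have distance at most $1$ in $Z$. Then either $d(x,y)\leq 1$, or both points lie in the $1$-neighbourhood of one member of the family. This neighbourhood is convex and its image has diameter at most $2$. Since geodesics of the graph stay uniformly close to those of $\BB$, the criterion applies with constants that do not depend on the family.
\end{proof}

Let a group $L$ act isometrically on a $\delta$-hyperbolic geodesic space. A \textit{rotating family} consists of an invariant set $C$ of points, called apices, and subgroups $H_c\leq L$, for $c\in C$, such that $H_c$ fixes $c$ and $H_{gc}=gH_cg^{-1}$. It is \textit{very rotating} if the following holds for all $c\in C$ and $h\in H_c\setminus\{1\}$: whenever $d(x,c),d(y,c)\in[20\delta,40\delta]$ and $d(hx,y)\leq 15\delta$, every geodesic from $x$ to $y$ contains $c$. This notion originates with Gromov.

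\begin{theorem}[{Dahmani--Guirardel--Osin \cite[Theorem 5.3 and Section 5.2]{DGO}}]\label{thmDGO}
There is $\rho=\rho(\delta)\geq\max\{2,200\delta\}$ such that the following holds for every very rotating family whose apices are at pairwise distance at least $\rho$. The group $K=\langle H_c\mid c\in C\rangle$ is the free product of the groups $H_c$ with $c$ in some subset $C_0\subset C$, and the quotient of the space by $K$ is hyperbolic.
\end{theorem}

We also need three standard results on fundamental groups.

\begin{theorem}\label{thmPi1}
The following hold:
\begin{enumerate}
\item if a discrete group $L$ acts properly on a simply connected manifold $W$, then $\pi_1(W/L)$ is the quotient of $L$ by the subgroup generated by the elements with a fixed point;
\item a resolution of a complex variety with quotient singularities induces an isomorphism on fundamental groups;
\item a general hyperplane section of a smooth connected quasi-projective variety of dimension at least $3$ is smooth and connected, and has the same fundamental group.
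\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Arm}, \cite[Theorem 7.8]{Kol93} and \cite[Theorem 1.1.3]{HL}, respectively.
\end{proof}

\section{A fake projective plane in a ball quotient of dimension five}\label{secLattice}

Let $\zeta$ be a primitive cube root of unity and put
\[
k=\QQ(\sqrt5),\qquad E=\QQ(\sqrt{-15}),\qquad \ell=k(\zeta)=E(\zeta).
\]
The prime $2$ is inert in $k$ and splits in $E$. Thus $\ell$ has two places above $2$, each with residue field $\FF_4$ and local degree $2$ over $E$. The discriminant of $\ell$ is $225$, so its Minkowski bound is less than $3$ and its class number is $1$. Its group of roots of unity is $\mu_6$.

\subsection*{The fake projective plane}
A \textit{fake projective plane} is a compact quotient of $\BB^2$ by a torsion-free lattice which has the Betti numbers of $\mathbb P^2$. We use the plane labelled $(\mathcal C_2,p=2,\emptyset,d_3D_3)$ by Cartwright and Steger.

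\begin{theorem}[Prasad--Yeung \cite{PY}, Cartwright--Steger \cite{CS}]\label{thmFPP}
There is a central division algebra $D$ of degree $3$ over $\ell$, ramified exactly at the two places above $2$, with an involution $\iota$ inducing complex conjugation on $\ell$, such that the $k$-group $SU(D,\iota)$ is $SU(2,1)$ at one real place and $SU(3)$ at the other. Moreover, there are lattices $\Pi\lhd\Pi^+\leq\Pi_{\max}$ of $PU(2,1)$, contained in $PU(D,\iota)(k)$, such that:
\begin{enumerate}
\item $\Pi_{\max}$ is the normalizer of a principal arithmetic subgroup of $SU(D,\iota)(k)$ whose parahoric subgroups are hyperspecial at all odd places of $k$ that split in $\ell$;
\item $[\Pi_{\max}:\Pi]=9$ and $[\Pi^+:\Pi]=3$;
\item $\BB^2/\Pi$ is a fake projective plane with $H_1(\Pi;\ZZ)\cong\ZZ/14$;
\item the topological space $\BB^2/\Pi^+$ has fundamental group $\ZZ/14$.
\end{enumerate}
\end{theorem}

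Here a principal arithmetic subgroup is the group of $k$-points lying in a coherent family of parahoric subgroups, one at each finite place. The homology of this plane is also tabulated in \cite{CK}. Borisov and Fatighenti \cite{BF} give explicit equations for the plane and for the quotient in (4), whose universal cover they realise as a linear section of the Grassmannian $\mathrm{Gr}(3,6)$.

We need to lift $\Pi^+$ to the unitary group $U=\{x\in D\mid x^\iota x=1\}$. Let $\ell^1=U\cap\ell$ and let $\Nrd:D\to\ell$ be the reduced norm. Every element of $PU(D,\iota)(k)$ is represented by some $x\in D^\times$ with $x^\iota x=\nu\in k^\times$, and then $\nu x/\Nrd(x)\in U$. Hence $PU(D,\iota)(k)=U/\ell^1$.

\begin{lemma}\label{lemLift}
The group $\widetilde\Pi=\{x\in U\mid \Nrd(x)\in\mu_6,\ x\ell^1\in\Pi^+\}$ maps onto $\Pi^+$ with kernel $\mu_6$.
\end{lemma}

\begin{proof}
The assertion on the kernel is clear. Let $x\in U$ represent an element of $\Pi^+$ and put $c=\Nrd(x)\in\ell^1$. We claim that all valuations of $c$ are divisible by $3$. At a place which is not split over $k$ the valuation is zero, because $c\bar c=1$. At an odd split place $v$ the element $x$ normalizes a conjugate of $SL(3,\mathcal O_v)$, so it lies in a conjugate of $\ell_v^\times GL(3,\mathcal O_v)$.

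Now let $v$ lie above $2$. The quotient of $D_v^\times/\ell_v^\times$ by the principal units is $(\FF_{64}^\times/\FF_4^\times)\rtimes\ZZ/3$. This gives a homomorphism $\phi$ from $\Pi_{\max}$ to the non-abelian group $\ZZ/7\rtimes\ZZ/3$, whose composition with the projection to $\ZZ/3$ is $v\circ\Nrd$ modulo $3$. By strong approximation the principal arithmetic subgroup is dense in $SL(1,D_v)$, so the image of $\phi$ contains $\ZZ/7$. Since $\Pi$ has index $9$ and has no quotient of order $3$, we get $\phi(\Pi)=\ZZ/7$.

By Theorem \ref{thmFPP}(2)--(4), the homomorphism $\Pi^+\to\pi_1(\BB^2/\Pi^+)$ restricts to the abelianization map of $\Pi$. Thus $\Pi^+$ acts trivially on $H_1(\Pi;\ZZ)$, and $\phi(\Pi^+)$ centralizes $\ZZ/7$. This forces $\phi(\Pi^+)=\ZZ/7$ and proves the claim.

As $\ell$ has class number $1$, we can write $c=ua^3$ with $u$ a unit. Then $c^2=c/\bar c=(u/\bar u)(a/\bar a)^3$, and so $c=(\bar u/u)\lambda^3$ with $\lambda=c\bar a/a\in\ell^1$. By Kronecker's theorem $\bar u/u$ is a root of unity. Hence $\lambda^{-1}x\in\widetilde\Pi$.
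\end{proof}

\subsection*{The ambient lattice}
The local invariants of $D$ above $2$ are $1/3$ and $-1/3$. Let $A$ be the central division algebra of degree $6$ over $E$ with invariants $1/6$ and $-1/6$ at the corresponding places of $E$, and $0$ elsewhere. Then $A\otimes_E\ell$ is Brauer equivalent to $D$ and has index $6/[\ell:E]$. Therefore $\ell$ embeds in $A$ over $E$, with centralizer isomorphic to $D$. We identify $D$ with this centralizer.

We have $A\otimes_\QQ\RR=\mathrm{End}(\CC^6)$. The subalgebra $D\otimes_\QQ\RR\cong M_3(\CC)\times M_3(\CC)$ determines a splitting $\CC^6=W_1\oplus W_2$, where $W_1$ corresponds to the place of $k$ at which $SU(D,\iota)$ is non-compact.

\begin{lemma}\label{lemInvolution}
The involution $\iota$ extends to an involution $\dagger$ of $A$ which is adjoint to a Hermitian form on $\CC^6$ with the following properties: $W_1\perp W_2$, the signature on $W_1$ is $(2,1)$, and $W_2$ is positive definite.
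\end{lemma}

\begin{proof}
The corestriction of $A$ to $\QQ$ is trivial, so $A$ has an involution of the second kind \cite[Theorem 3.1]{KMRT}. It agrees with $\iota$ on $E$. By Kneser's extension theorem \cite[Theorem 4.14]{KMRT}, it follows that $\iota$ extends to an involution of $A$. This extension is adjoint to a Hermitian form $h$ on $\CC^6$. The projections to $W_1$ and $W_2$ lie in $k\otimes\RR$ and are thus self-adjoint. Hence $W_1\perp W_2$, and $h$ is indefinite on $W_1$ and definite on $W_2$. For $u\in k^\times$ the form $h(\cdot,u\,\cdot)$ defines another involution of $A$ extending $\iota$. We conclude by choosing the two signs of $u$ appropriately.
\end{proof}

Thus $\BB$ is the set of negative lines in $\CC^6$, and those in $W_1$ form a totally geodesic subspace $Y\cong\BB^2$. By Lemma \ref{lemLift}, the group $\widetilde\Pi$ is commensurable with an arithmetic subgroup of $SU(D,\iota)(k)$. So it preserves a full $\ZZ$-lattice in $A$ under left multiplication, and is contained in a maximal order $\mathcal O\subset A$. We define
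\[
\Lambda=\{x\in\mathcal O^\times\mid x^\dagger x=1\}/\{\pm1\}.
\]
The units of $E$ are $\pm1$, so $\Lambda$ embeds in $PU(5,1)$. It is an arithmetic lattice, and it is cocompact because $A$ is a division algebra. For odd $N$, let $\Lambda(N)\lhd\Lambda$ be the image of the group of elements with $x\equiv1$ modulo $N\mathcal O$. Each non-trivial element of $\Lambda$ lies in only finitely many of these subgroups.

\begin{theorem}\label{thmPadic}
Let $N$ be odd and $\Lambda(N)\leq L\leq\Lambda$. For $j\neq5$, the space $H^j(L;\RR)$ is zero if $j$ is odd and is spanned by $\omega^{j/2}$ if $j$ is even.
\end{theorem}

\begin{proof}
This is a combination of two known theorems. Consider a division algebra of degree $d$ over an imaginary quadratic field, with invariants $\pm1/d$ above a split prime $p$, and with an involution of the second kind of signature $(d-1,1)$. Take the Shimura variety of its group of unitary similitudes, at a level which is maximal at $p$ and sufficiently small away from $p$. By Rapoport and Zink \cite[Theorem 6.50]{RZ} and Varshavsky \cite[Main Theorem]{Var}, its geometric components over $\overline{\QQ}_p$ are quotients of Drinfeld's space of dimension $d-1$ by torsion-free cocompact lattices in $PGL(d,\QQ_p)$. By Schneider and Stuhler \cite[Section 5]{SS}, such quotients have the Betti numbers of $\mathbb P^{d-1}$ in every degree other than $d-1$.

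We apply this with $d=6$ and $p=2$. The ring $\mathcal O\otimes\ZZ_2$ is the unique maximal order of $A\otimes\QQ_2$, so the level defined by an odd integer $N'$ is maximal at $2$. A similitude in $\mathcal O^\times$ has multiplier $\pm1$, and $-1$ is excluded by the signature. Hence $\BB/\Lambda(N')$ is a component of such a Shimura variety, for a suitable odd multiple $N'$ of $N$. Finally, $H^*(L;\RR)$ injects into $H^*(\Lambda(N');\RR)$ and contains the non-zero classes $1,\omega,\dots,\omega^5$.
\end{proof}

Let $\Delta$ be the stabilizer of $Y$ in $\Lambda$, and let $H\lhd\Delta$ be the subgroup generated by all elements of finite order of $\Delta$. Since $\zeta\in\widetilde\Pi$, we may regard $\zeta$ as an element of order $3$ of $\Delta$.

\begin{proposition}\label{propLattice}
The following hold:
\begin{enumerate}
\item $\Delta$ acts cocompactly on $Y$, and $H$ has finite index in $\Delta$;
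\item $1,\omega,\omega^2$ is a basis of $H^*(\Delta;\RR)$;
\item $\zeta$ is central in $\Delta$, and its fixed set in $\BB\cup\partial\BB$ is $Y\cup\partial Y$;
\item every non-trivial finite cyclic subgroup of $\Delta$ contains $\zeta$;
\item the fixed set in $\BB$ of a non-trivial element of $\Lambda$ has complex dimension at most $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Delta$ acts properly on $Y$ and contains $\widetilde\Pi/\{\pm1\}$, which acts through the cocompact lattice $\Pi^+$. So this subgroup has finite index in $\Delta$. By Theorems \ref{thmFPP}(4) and \ref{thmPi1}(1), the torsion elements of $\Pi^+$ generate a subgroup of finite index. Their lifts to $\widetilde\Pi$ are again torsion, which proves (1). The quotient of $\Delta$ by the finite kernel of its action on $Y$ contains $\Pi$ with finite index. Hence $H^*(\Delta;\RR)$ injects into $H^*(\Pi;\RR)$, which proves (2).

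Since $\zeta\notin E$, it acts on $W_1$ and $W_2$ by distinct scalars. As $W_2$ is positive definite, all of its non-positive eigenlines lie in $W_1$. Elements of $\Delta$ preserve $W_1$ and $W_2=W_1^\perp$, so their representatives in $A$ commute with $\zeta$. This proves (3) and shows that these representatives lie in $D$.

Let $x\in D^\times$ have finite order. Then $\ell(x)$ is a field of degree $1$ or $3$ over $\ell$. Adjoining to $\ell$ a root of unity of order $4$, $5$, $27$, or of prime order $q\geq7$, gives an extension of degree $2$, $2$, $9$, or $q-1$, respectively. Therefore the order of $x$ divides $18$. If $x\neq\pm1$, then $\langle x\rangle$ contains the cube roots of unity of $\ell(x)$. This proves (4).

Finally, an element $x\in A\setminus E$ generates a field of degree at least $2$ over $E$. Each of its eigenvalues on $\CC^6$ has multiplicity $6/[E(x):E]\leq3$, which proves (5).
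\end{proof}

\section{A K\"ahler quotient with linear Dehn function}\label{secQuotient}

The elements that we want to kill have fixed points in $\BB$. The next lemma shows that they nevertheless have large displacement far from $Y$.

\begin{lemma}\label{lemDisplacement}
For every $a>0$ there is $r>0$ such that $d(x,hx)>a$ for all $h\in\Delta\setminus\{1\}$ and all $x\in\BB$ with $d(x,Y)\geq r$.
\end{lemma}

\begin{proof}
Otherwise there are $h_i\in\Delta\setminus\{1\}$ and $x_i\in\BB$ with $d(x_i,Y)\to\infty$ and $d(x_i,h_ix_i)\leq a$. Let $y_i$ be the orthogonal projection of $x_i$ to $Y$. After conjugating in $\Delta$, we may assume that the $y_i$ lie in a compact set. The projection is equivariant and $1$-Lipschitz, so $d(y_i,h_iy_i)\leq a$. After passing to a subsequence, $h_i=h$ is constant and $x_i$ converges to the endpoint $\xi$ of a ray orthogonal to $Y$. Thus $h$ fixes the point $\xi\in\partial\BB\setminus\partial Y$.

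The line $\xi$ is spanned by an isotropic vector $w_1+w_2$ with $w_i\in W_i$ and $w_2\neq0$. Then $w_1$ is a negative eigenvector of $h$. So $h$ fixes a point of $\BB$ and has finite order. By Proposition \ref{propLattice}(4), $\zeta$ is a power of $h$ and fixes $\xi$. This contradicts Proposition \ref{propLattice}(3).
\end{proof}

\begin{lemma}\label{lemSeparation}
Let $R>0$. For all sufficiently large odd $N$, the group $\Lambda(N)$ is torsion-free, and distinct translates of $Y$ under $\Lambda(N)\Delta$ are at distance at least $R$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is cocompact, only finitely many of its conjugacy classes contain an element which moves some point by at most $2R$. For large $N$, the normal subgroup $\Lambda(N)$ therefore contains no non-trivial element of this kind. In particular it is torsion-free.

It suffices to consider $g\in\Lambda(N)$ with $d(y,gY)<R$ for some $y\in Y$. The element $g\zeta g^{-1}$ fixes $gY$ pointwise, so $g\zeta g^{-1}\zeta^{-1}$ moves $y$ by at most $2R$. This commutator lies in $\Lambda(N)$ and is thus trivial. Comparing the fixed sets of $g\zeta g^{-1}$ and $\zeta$, we obtain $gY=Y$.
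\end{proof}

We now fix the constants, in the following order. Take $\delta$ from Lemma \ref{lemCollapse} and $\rho$ from Theorem \ref{thmDGO}. Take $r$ from Lemma \ref{lemDisplacement} with $a=100\delta$, and $N$ from Lemma \ref{lemSeparation} with $R=2r+\rho$. Define
\[
L=\Lambda(N)\Delta,\qquad K=\langle gHg^{-1}\mid g\in L\rangle,\qquad G=L/K.
\]
Note that $\Delta$ is the stabilizer of $Y$ in $L$. For $c=g\Delta$ in $C=L/\Delta$, we write $Y_c=gY$ and $H_c=gHg^{-1}$.

\begin{proposition}\label{propHyperbolic}
The group $G$ is hyperbolic. Moreover, $K\cap\Delta=H$, and $K$ is the free product of the groups $H_c$, where $c$ runs through a set of representatives of the $K$-orbits in $C$.
\end{proposition}

\begin{proof}
Call the closed $r$-neighbourhoods of the $Y_c$ \textit{tubes}. They are convex and at pairwise distance at least $\rho$. Let $Z$ be obtained from $\BB$ by collapsing the tube around each $Y_c$ to a point, which we denote by $c$.

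The distance between two given points of $Z$ is an infimum over chains of segments joining these points and tubes. The family of tubes is locally finite, and consists of a single $L$-orbit with cocompact stabilizers. So the distances occurring in such chains are attained, and take only finitely many values below any bound. Hence $Z$ is geodesic, and it is $\delta$-hyperbolic by Lemma \ref{lemCollapse}.

We check that the rotating family $(H_c)_{c\in C}$ is very rotating. Let $c,h,x,y$ be as in the definition, and suppose that some geodesic from $x$ to $y$ avoids $c$. It has length at most $80\delta$ and stays within $80\delta$ of $c$, so it contains no apex. A geodesic from $y$ to $hx$ stays at distance between $5\delta$ and $55\delta$ from $c$, so it contains no apex either. Their concatenation is a path of length at most $95\delta$ from $x$ to $hx$ in the complement of the tubes in $\BB$. This contradicts the choice of $r$.

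By Theorem \ref{thmDGO}, $Z/K$ is hyperbolic. Since $H$ acts cocompactly on the tube around $Y$, the images of the tubes in $\BB/K$ have the same finite diameter. A geodesic of length $t$ in $Z$ contains at most $t/\rho+1$ apices. It follows that the $1$-Lipschitz surjection $\BB/K\to Z/K$ is a quasi-isometry. As $G$ acts properly and cocompactly on the proper geodesic space $\BB/K$, it is hyperbolic.

Theorem \ref{thmDGO} also shows that $K$ is the free product of the $H_c$ with $c$ in some $C_0\subset C$. Let $c=g\Delta\in C$. The element $g\zeta g^{-1}\in K$ has order $3$, so it is conjugate in $K$ into a factor $H_{c_0}$. By Proposition \ref{propLattice}, every element of order $3$ in $H_{c_0}$ has fixed set $Y_{c_0}$. Hence $c$ lies in the $K$-orbit of $c_0$. Next, suppose that $g\in K$ maps $c_0\in C_0$ to $c_1\in C_0$. Then $g$ conjugates the free factor $H_{c_0}$ to $H_{c_1}$, so $c_0=c_1$ and $g\in H_{c_0}$. Thus $C_0$ is a set of orbit representatives, and the stabilizer in $K$ of every $c\in C$ is $H_c$.
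\end{proof}

The group $L$ may have torsion which does not lie in $K$. For this reason we only resolve some of the singularities of $\BB/L$, and avoid the others by taking hyperplane sections.

\begin{proposition}\label{propKahler}
The group $G$ is the fundamental group of a smooth complex projective surface.
\end{proposition}

\begin{proof}
The space $X=\BB/L$ is the quotient of the projective manifold $\BB/\Lambda(N)$ by a finite group. It is thus a normal projective variety of dimension $5$ with quotient singularities. By Proposition \ref{propLattice}(5), its singular locus is the image of the set of points with non-trivial stabilizer, and has dimension at most $2$.

Suppose that $g\in L\setminus\{1\}$ fixes a point of $Y_c$. Then $gY_c=Y_c$ by Lemma \ref{lemSeparation}. Since $g$ has finite order, it lies in $H_c$, and its fixed set is contained in $Y_c$ by Proposition \ref{propLattice}(3),(4). So every fixed set either lies in some $Y_c$ or is disjoint from all of them. Consequently the singular locus of $X$ is a disjoint union $T\sqcup T'$ of closed subvarieties, where $T$ is the image of $Y$.

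The preimage of $X\setminus T'$ in $\BB$ is the complement of a locally finite union of complex submanifolds of codimension at least $3$, so it is simply connected. The elements of $L$ with a fixed point in it are exactly the torsion elements of the groups $H_c$, and they generate $K$. By Theorem \ref{thmPi1}(1), we have $\pi_1(X\setminus T')\cong G$.

By Hironaka's theorem there is an ideal sheaf with zero set $T\sqcup T'$ whose blow-up is smooth. It is the product of two ideal sheaves with zero sets $T$ and $T'$. Let $X'$ be the blow-up of the first one. Then $X'$ is projective, its singular locus is a copy of $T'$, and its smooth locus is a resolution of $X\setminus T'$. By Theorem \ref{thmPi1}(2), this smooth locus has fundamental group $G$. Three general hyperplanes cut out a projective surface in $X'$ which misses $T'$, because $\dim T'\leq2$. By Theorem \ref{thmPi1}(3), this surface is smooth and connected, with fundamental group $G$.
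\end{proof}

\section{Betti numbers}\label{secBetti}

The free product decomposition of $K$ determines the rational homology of $G$. Arguments of this kind are developed for general Dehn fillings by Petrosyan and Sun \cite{PS}.

\begin{proposition}\label{propBetti}
We have $b_j(G)=0$ for $1\leq j\leq4$, and $b_j(G)=b_j(L)$ for $j\geq5$. In particular $b_{10}(G)=1$, so $G$ is neither finite nor virtually cyclic.
\end{proposition}

\begin{proof}
All homology groups in this proof have rational coefficients. Let $q>0$. By Proposition \ref{propHyperbolic}, $H_q(K)$ is the direct sum of the spaces $H_q(H_c)$, one for each $K$-orbit in $C$. The group $G$ permutes the summands transitively, and the stabilizer of $H_q(H)$ is the finite subgroup $F=\Delta/H$ of $G$. Hence $H_q(K)=\mathrm{Ind}_F^GH_q(H)$.

Consider the Hochschild--Serre spectral sequence of $1\to K\to L\to G\to1$. By Shapiro's lemma,
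\[
E^2_{p,q}=H_p(F;H_q(H))=\begin{cases}H_q(\Delta)&\text{if }p=0,\\0&\text{if }p>0,\end{cases}\qquad(q>0),
\]
while $E^2_{p,0}=H_p(G)$. The spectral sequence is concentrated on the two axes and so reduces to a long exact sequence
\[
\cdots\to H_j(\Delta)\to H_j(L)\to H_j(G)\to H_{j-1}(\Delta)\to\cdots\to H_1(L)\to H_1(G)\to0,
\]
in which the maps $H_j(\Delta)\to H_j(L)$ are induced by the inclusion. By Theorem \ref{thmPadic} and Proposition \ref{propLattice}(2), these maps are isomorphisms for $j\leq4$, and $H_j(\Delta)=0$ for $j\geq5$. The result follows.
\end{proof}

\section{Unitary coefficients}\label{secUnitary}

Let $V$ be a unitary representation of $L$. The cohomology $H^*(L;V)$ is computed by the equivariant $V$-valued cochains of an $L$-invariant smooth triangulation of $\BB$. They form a complex of Hilbert spaces $C^*(V)$ with bounded differentials. The \textit{reduced cohomology} $\overline H^*(L;V)$ is the quotient of the cocycles by the closure of the coboundaries. By de Rham's theorem, integration over simplices identifies $H^*(L;V)$ with the cohomology of the smooth equivariant $V$-valued forms on $\BB$.

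We use Hodge theory for these forms. Since $V$ defines a flat unitary bundle, the K\"ahler identities hold, and the Laplacian commutes with the Hodge star and with multiplication by $\omega$. If $\alpha$ is closed, the heat flow moves $\alpha$ within its cohomology class. By the spectral theorem it converges in all Sobolev norms to the orthogonal projection $\alpha_0$ of $\alpha$ to the harmonic forms. In particular, if $\alpha_0=0$, then $\alpha$ is trivial in reduced cohomology.

\begin{lemma}\label{lemRestriction}
Let $j\in\{1,2\}$. A class in $H^j(L;V)$ whose restriction to $H$ is zero has trivial image in $\overline H^j(L;V)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a closed form representing the class. Multiplication by $\omega^{5-j}$ is a pointwise isomorphism from $j$-forms to $(10-j)$-forms and commutes with the Laplacian. So there is a harmonic, hence closed, $j$-form $\beta$ with $\beta\wedge\omega^{5-j}=*\alpha_0$.

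Combining the wedge product with the inner product of $V$, we obtain a closed $L$-invariant scalar $4$-form
\[
\gamma=\langle\alpha\wedge\beta\rangle\wedge\omega^{2-j}.
\]
By Theorem \ref{thmPadic}, it is cohomologous to $t\omega^2$ for some $t\in\CC$. By assumption, $\alpha|_Y$ has an $H$-equivariant primitive, so $\gamma|_Y$ has an $H$-invariant primitive. Since $Y/H$ is a compact orbifold, Stokes' theorem gives
\[
t\int_{Y/H}\omega^2=\int_{Y/H}\gamma=0.
\]
Thus $t=0$, and therefore
\[
\|\alpha_0\|^2=\int_{\BB/L}\langle\alpha\wedge*\alpha_0\rangle=\int_{\BB/L}\gamma\wedge\omega^3=0.\qedhere
\]
\end{proof}

To pass from reduced to ordinary cohomology we use the standard limiting argument, as in \cite{Sha,BS}.

\begin{proposition}\label{propUnitary}
For every unitary representation $V$ of $G$, we have $H^1(G;V)=H^2(G;V)=0$.
\end{proposition}

\begin{proof}
Regard $V$ as a representation of $L$. The groups $H$ and $K$ act trivially on $V$ and are generated by torsion, so $H^1(H;V)=H^1(K;V)=0$. By the five term exact sequence, the inflation maps
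\begin{equation}\label{eqInflation}
H^j(G;V)\to H^j(L;V),\qquad j=1,2,
\end{equation}
are injective. By Lemma \ref{lemRestriction}, $\overline H^1(L;V)=0$. Equivalently, the combinatorial Laplacian $dd^*+d^*d$ is injective on $C^1(V)$.

This holds for every unitary representation of $G$, and in particular for the ultrapowers of $V$. A sequence of unit vectors in $C^1(V)$ on which the Laplacian tends to zero would define a non-zero element of its kernel for an ultrapower. Hence the Laplacian is bounded below on $C^1(V)$. It follows that $H^1(L;V)=0$, so that $H^1(G;V)=0$.

Since $d^*$ vanishes on the orthogonal complement of the $1$-cocycles, $d$ is bounded below on this complement. Thus $d:C^1(V)\to C^2(V)$ has closed image, and $H^2(L;V)=\overline H^2(L;V)$. A class inflated from $G$ restricts to zero on $H$, so it vanishes by Lemma \ref{lemRestriction}. The injectivity of \eqref{eqInflation} now gives $H^2(G;V)=0$.
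\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Combine Propositions \ref{propHyperbolic}, \ref{propKahler}, \ref{propBetti} and \ref{propUnitary}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corRigid}]
Property (T) follows from the vanishing of $H^1$ by the Delorme--Guichardet theorem \cite[Section 2.12]{BHV}. If $G'\leq G$ has finite index, then $H^j(G';\CC)=H^j(G;\CC[G/G'])=0$ for $j=1,2$.

Let $\tau:G\to GL(m,\CC)$ be irreducible, and let $M=\BB/\Lambda(N)$. The induced representation of the normal subgroup $\Lambda(N)\lhd L$ is semisimple. By the theorems of Corlette and of Siu and Sampson (see \cite{ABCKT}), there is an equivariant pluriharmonic map $f:\BB\to GL(m,\CC)/U(m)$. The $(1,1)$-part of the pulled back metric defines a closed semipositive form $\eta$ on $M$, whose class is a multiple of $\omega$ by Theorem \ref{thmPadic}. The restriction $f|_Y$ descends to a harmonic map from the compact manifold $Y/(H\cap\Lambda(N))$ to a simply connected space of non-positive curvature, so it is constant. Hence the class of $\eta$ is zero and $\int_M\eta\wedge\omega^4=0$. Thus $f$ is constant, and $\tau$ is unitary.

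Now $\tau$ has finite determinant, and $H^1(G;\mathrm{End}(\tau))=0$ by Proposition \ref{propUnitary}. Esnault and Groechenig \cite[Theorem 1.1]{EG} proved that an irreducible representation with these two properties of the fundamental group of a smooth projective variety is defined over the ring of integers of a number field. All Galois conjugates of $\tau$ are irreducible, and so they are bounded by the previous paragraph. Therefore $\tau$ has finite image.

It follows that an arbitrary representation of $G$ is unipotent on a subgroup of finite index. It is trivial on this subgroup, because the first Betti number of the subgroup vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corKH}]
The first assertion follows from Corollary \ref{corRigid} and Hopf's exact sequence $\pi_2(M)\to H_2(M;\ZZ)\to H_2(\pi_1M;\ZZ)\to0$. Every K\"ahler form on $M$ therefore has non-zero integral over some sphere. As spheres lift to the universal cover, the lifted form is not exact.
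\end{proof}

\section{Questions}\label{secQuestions}

The range of degrees in Theorem \ref{thmMain}(3) is dictated by the dimension of $Y$. To extend it by the same method one would need lattices of higher dimension which are virtually generated by torsion.

\begin{question}
Is there, for every $n$, an infinite hyperbolic K\"ahler group with $b_1=\dots=b_n=0$? Is there one which is rationally acyclic?
\end{question}

By Corollary \ref{corRigid} the group $G$ is not linear over $\CC$, but our proof gives little information about its finite quotients.

\begin{question}
Is $G$ residually finite? Is its profinite completion infinite?
\end{question}

Finally, hyperbolic groups have a great many hyperbolic quotients, whereas the relations that we can impose within the class of K\"ahler groups are very special. A positive answer to the next question would show that every fixed point property of a non-elementary hyperbolic group is shared by an infinite K\"ahler group.

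\begin{question}
Does every non-elementary hyperbolic group have an infinite K\"ahler quotient?
\end{question}

\begin{thebibliography}{99}

\bibitem{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick and D. Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem{Arm} M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group, \emph{Proc. Cambridge Philos. Soc.} 64 (1968).

\bibitem{BS} U. Bader and R. Sauer, Higher Kazhdan property and unitary cohomology of arithmetic groups, arXiv:2308.06517.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

\bibitem{BK} F. Bogomolov and L. Katzarkov, Complex projective surfaces and infinite groups, \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem{BF} L. Borisov and E. Fatighenti, New explicit constructions of surfaces of general type, arXiv:2004.02637.

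\bibitem{CS} D. I. Cartwright and T. Steger, Enumeration of the 50 fake projective planes, \emph{C. R. Math. Acad. Sci. Paris} 348 (2010), 11--13, and the accompanying data files.

\bibitem{CK} F. Catanese and J. Keum, The bicanonical map of fake projective planes with an automorphism, \emph{Int. Math. Res. Not.} (2020).

\bibitem{Clo} L. Clozel, On the cohomology of Kottwitz's arithmetic varieties, \emph{Duke Math. J.} 72 (1993).

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, \emph{Mem. Amer. Math. Soc.} 245 (2017).

\bibitem{Der} M. Deraux, A negatively curved K\"ahler threefold not covered by the ball, \emph{Invent. Math.} 160 (2005).

\bibitem{EG} H. Esnault and M. Groechenig, Cohomologically rigid local systems and integrality, \emph{Selecta Math.} 24 (2018).

\bibitem{Gro87} M. Gromov, Hyperbolic groups, in \emph{Essays in group theory}, MSRI Publ. 8, Springer, 1987.

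\bibitem{Gro91} M. Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory, \emph{J. Differential Geom.} 33 (1991).

\bibitem{HL} H. A. Hamm and L\^e D. T., Lefschetz theorems on quasi-projective varieties, \emph{Bull. Soc. Math. France} 113 (1985).

\bibitem{HW} W. Hu and P. Wu, Projective surfaces with infinite fundamental group and trivial profinite completion, arXiv:2611.17847.

\bibitem{KR} I. Kapovich and K. Rafi, On hyperbolicity of free splitting and free factor complexes, \emph{Groups Geom. Dyn.} 8 (2014).

\bibitem{Kli} B. Klingler, On the cohomology of K\"ahler groups, arXiv:1005.2835.

\bibitem{KKM} B. Klingler, V. Koziarz and J. Maubon, On the second cohomology of K\"ahler groups, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Colloq. Publ. 44, Amer. Math. Soc., 1998.

\bibitem{Kol93} J. Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties, \emph{Invent. Math.} 113 (1993).

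\bibitem{Kol95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton Univ. Press, 1995.

\bibitem{LT} C. Llosa Isenrich and R. Tessera, On the Dehn functions of K\"ahler groups, arXiv:1807.03677.

\bibitem{MS} G. D. Mostow and Y.-T. Siu, A compact K\"ahler surface of negative curvature not covered by the ball, \emph{Ann. of Math.} 112 (1980).

\bibitem{PS} N. Petrosyan and B. Sun, Cohomology of group theoretic Dehn fillings II, \emph{Adv. Math.} 437 (2024).

\bibitem{PY} G. Prasad and S.-K. Yeung, Fake projective planes, \emph{Invent. Math.} 168 (2007), 321--370; addendum, 182 (2010).

\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

\bibitem{Rez} A. Reznikov, Structure of K\"ahler groups, I: second cohomology, arXiv:math/9903023.

\bibitem{SS} P. Schneider and U. Stuhler, The cohomology of $p$-adic symmetric spaces, \emph{Invent. Math.} 105 (1991).

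\bibitem{Sha} Y. Shalom, Rigidity of commensurators and irreducible lattices, \emph{Invent. Math.} 141 (2000).

\bibitem{ST} M. Stover and D. Toledo, Residual finiteness of central extensions of arithmetic lattices in $PU(n,1)$, \emph{Michigan Math. J.} 72 (2022).

\bibitem{Tol} D. Toledo, Projective varieties with non-residually finite fundamental group, \emph{Publ. Math. IH\'ES} 77 (1993).

\bibitem{Var} Y. Varshavsky, $p$-adic uniformization of unitary Shimura varieties, \emph{Publ. Math. IH\'ES} 87 (1998).

\bibitem{Ven} T. N. Venkataramana, Cohomology of compact locally symmetric spaces, \emph{Compositio Math.} 125 (2001).

\end{thebibliography}

\end{document}
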